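\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,times,enumitem}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}}\newcommand{\Gm}{\mathbf G_m}
\newcommand{\X}{\mathscr X}\newcommand{\Y}{\mathscr Y}\newcommand{\E}{\mathscr E}
\newcommand{\real}{\mathfrak R}\newcommand{\HZ}{\mathrm H\Z}
\newcommand{\MGL}{\mathrm{MGL}}\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BGL}{\mathrm{BGL}}\newcommand{\BSL}{\mathrm{BSL}}\newcommand{\BU}{\mathrm{BU}}
\newcommand{\Map}{\operatorname{Map}}\newcommand{\map}{\operatorname{map}}
\newcommand{\uMap}{\underline{\operatorname{Map}}}
\newcommand{\colim}{\operatorname{colim}}\newcommand{\Spec}{\operatorname{Spec}}
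\newcommand{\Oi}{\Omega^{\infty}}\newcommand{\Si}{\Sigma^{\infty}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{questionintro}[thmintro]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Algebraic vector bundles and polynomial maps of spheres over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the subfields of $\C$ containing $\sqrt{-1}$ over which a given topological vector bundle on $\CP^n$ has a motivic lift, and those over which a given element of $\pi_n(S^m)$ is represented by a polynomial map of quadrics. In each case there is a smallest such field. It is an abelian number field, determined by an action of $\widehat\Z^\times$ in classical homotopy theory.
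\end{abstract}

\section{Introduction}
Let $k$ be a subfield of $\C$. Passing to complex points turns an algebraic vector bundle on a smooth $k$-variety into a topological one, and a $k$-morphism into a continuous map. We study how the image of this operation depends on $k$, in two cases.

First, let $X_n$ be the complement of the incidence divisor in $\PP^n\times(\PP^n)^\vee$. This affine variety is $\A^1$-equivalent to $\PP^n$, and its rank $r$ bundles are classified by $[\PP^n,\BGL_r]_{\A^1}$ \cite{AHW1}. We call a topological complex vector bundle $V$ on $\CP^n$ \emph{defined over $k$} if its pullback to $X_n(\C)$ underlies an algebraic bundle on $X_{n,k}$.

Second, let $Q_{2n-1}$ and $Q_{2n}$ be the affine quadrics $\sum_{j=1}^nx_jy_j=1$ and $\sum_{j=1}^nx_jy_j=z(1-z)$. Then $Q_n(\C)\simeq S^n$, and over $\Q(i)$ the variety $Q_n$ is isomorphic to $\sum_{j=0}^nx_j^2=1$. We call $\alpha\in\pi_n(S^m)$ \emph{defined over $k$} if it is represented by a $k$-morphism $Q_n\to Q_m$. Wood \cite{Wood} asked whether every $\alpha$ is defined over $\C$.

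For an odd prime $p$, Asok, Fasel and Hopkins \cite{AFH} showed that $\alpha_1\in\pi_{2p}(S^3)$, $\alpha_1^2\in\pi_{4p-3}(S^3)$ and the rank $2$ bundle $\xi_p$ of Rees \cite{Rees} on $\CP^{2p-1}$ are defined over $\Q(\mu_p)$. The root of unity is used in their weight-shifting construction. They also treated $p=2$, where Fasel and Hornslien \cite{FH} have since found explicit formulas over $\Z$. Gant and Williams \cite{GW} compared motivic and classical homotopy groups of spheres in the stable range.

Most recently, Asok, Bachmann and Hopkins \cite{ABHsurvey} announced, with an outline of the proof, that every $\alpha$ and every $V$ is defined over $\C$. Their result on bundles holds for all even cellular affine varieties. By specialization, each $\alpha$ or $V$ is then defined over some unspecified number field. This leaves the following problem.

\begin{questionintro}\label{q:main}
Over which fields is a given vector bundle on $\CP^n$, or a given element of $\pi_n(S^m)$, defined?
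\end{questionintro}

Sullivan's Galois symmetry \cite{Sullivan} provides a necessary condition. For $a\in\widehat\Z^\times$, let $\psi^a$ be the unstable Adams operation on the profinite completion of $\BU(r)$. Let $[a]$ be the self-equivalence of the completion of $S^m$, or of $\CP^n$, that multiplies the lowest reduced homology group by $a$. On homotopy classes of maps between completions, put
\begin{equation}\label{eq:action}
a\cdot V=\psi^a\circ V\circ[a]^{-1},\qquad
a\cdot\alpha=a^{-q}\,([a^w]\circ\alpha),\quad\text{where } q=\lceil n/2\rceil,\ w=\lceil m/2\rceil .
\end{equation}
Identify $\widehat\Z^\times$ with $\operatorname{Gal}(\Q(\mu_\infty)/\Q)$, and let $\Q(V)$ and $\Q(\alpha)$ be the fixed fields of the stabilizers of $V$ and $\alpha$. These fields are often easy to compute. If $\alpha$ has order $N$, and either $\alpha$ is a suspension or $m=3$, then $a\cdot\alpha=a^{w-q}\alpha$, so that
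\begin{equation}\label{eq:explicit}
\Q(\alpha)\text{ is the subfield of $\Q(\mu_N)$ fixed by }\{a\in(\Z/N)^\times: a^{q-w}=1\}.
\end{equation}
Our main results answer Question~\ref{q:main} for all fields containing $i$, in all dimensions and ranks.

\begin{thmintro}[See Theorem~\ref{thm:bundles}]\label{ti:bundles}
Let $V$ be a topological complex vector bundle on $\CP^n$. Then $\Q(V)$ is a finite abelian extension of $\Q$. Every field over which $V$ is defined contains $\Q(V)$, and $V$ is defined over $\Q(V)(i)$.
\end{thmintro}

\begin{thmintro}[See Theorem~\ref{thm:spheres}]\label{ti:spheres}
Let $\alpha\in\pi_n(S^m)$, with $n,m\ge1$. Then $\Q(\alpha)$ is a finite abelian extension of $\Q$. Every field over which $\alpha$ is defined contains $\Q(\alpha)$, and $\alpha$ is defined over $\Q(\alpha)(i)$. Moreover, $2\alpha$ is defined over $\Q(\alpha)$. In particular, so is $\alpha$ if it has odd order.
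\end{thmintro}

\begin{corintro}[See Examples~\ref{ex:roots} and \ref{ex:rees}]\label{ci}
Every $V$ and every $\alpha$ is defined over a cyclotomic field. All elements of all the groups $\pi_n(S^m)$ are defined over $k$ if and only if $k$ contains all roots of unity. For $p$ odd, each of $\alpha_1$, $\alpha_1^2$ and $\xi_p$ is defined over $k$ if and only if $\mu_p\subset k$.
\end{corintro}

\begin{remintro}
One cannot omit $i$ from Theorem~\ref{ti:spheres}: Toda's class $\kappa\in\pi_{30}(S^{16})$ has $\Q(\kappa)=\Q$, but is not defined over $\mathbb R$ (Example~\ref{ex:kappa}). We do not determine the further obstructions that occur when $i\notin k$. Nor do we address descent of bundles from $X_n$ to $\PP^n$.
\end{remintro}

\subsubsection*{Outline of the method}
Like \cite{ABHsurvey}, we reduce unstable questions to stable ones using an unstable Adams resolution, which is controlled by the Freudenthal theorem of \cite{ABH}. The argument of \cite{ABHsurvey} uses algebraic cobordism and the Bachmann--Hopkins solution of the Wilson space hypothesis. We use the sphere spectrum, and prove a one-sided substitute for that hypothesis in Section~\ref{ss:tower}. Thus none of the announced results is assumed.

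Section~\ref{ss:comparison} derives the form of the complex comparison that we need, and then an unstable Galois descent theorem over totally imaginary number fields. Stable results in a similar spirit are due to Bachmann, Burklund and Xu \cite{BBX}.

Descent leaves obstructions in degree $2$ Galois cohomology, which we remove by the two observations of Section~\ref{ss:models}. The Galois action on the relevant $\ell$-adic mapping spaces factors coherently through a group of $\ell$-cohomological dimension $1$. Furthermore, the $\ell$-adic maps obtained in this way are unramified outside a single prime, so their Brauer obstructions vanish by reciprocity. Section~\ref{ss:main} assembles the proofs.

\subsubsection*{Conventions}
Base fields are subfields of $\C$. We write $G_k$ for the absolute Galois group, $\chi\colon G_k\to\widehat\Z^\times$ for the cyclotomic character, and $\real$ for complex realization. Spaces and spectra are motivic unless the context is topological.

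We index spheres by $S^{p,q}=S^{p-q}\wedge\Gm^{\wedge q}$, which differs from \cite{AFH}. Thus $Q_n\simeq S^{n,\lceil n/2\rceil}$ \cite{ADF}. We put $\pi_{p,q}\Y=\pi_0\Map_*(S^{p,q},\Y)$. For $p>q$, the space $S^{p,q}/N$ is the cofiber of the degree $N$ map on the factor $S^{p-q}$.

Connectivity of spectra refers to the homotopy $t$-structure, so $S^{p,q}$ is $(p-q)$-connective. We write $f_t$ and $s_t$ for effective covers and slices, and $E_{<T}=E/f_TE$. Finally, $O(S^{p,q})$ is the class of weakly $S^{p,q}$-cellular spaces of \cite{ABH}. Its members are $(p-q-1)$-connected, have $q$-effective suspension spectra, and have $(p-1)$-connected realizations.

\section{Proofs of the main results}
\subsection{Tate motives and the unstable Adams tower}\label{ss:tower}
In this section $k$ is any subfield of $\C$. We use the following known results.
\begin{enumerate}[label=(\Alph*),noitemsep,topsep=2pt]
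\item If $p>q$ and $E$ is $q$-effective and $(p-q)$-connective, then $\Oi E\in O(S^{p,q})$ \cite[\S3]{ABH}. The functors $f_t$ preserve connectivity \cite[Proposition 4]{Bachmann}.
\item If $\Y\in O(S^{p,2})$ with $p\ge4$, then the fiber of $\Y\to\Oi\Si\Y$ lies in $O(S^{p+1,2})$. This follows by iterating \cite[Theorem 1]{ABH}, using \cite[Propositions 3.1.23 and 4.2.1]{ABH}.
\item For $t\ge1$, the motive of $K(\Z(t),2t)$ with $\F_\ell$-coefficients is a sum of Tate motives, and $\real K(\Z(t),2t)=K(\Z,2t)$ \cite[\S3]{VoeEM}.
\item The zeroth slice of the sphere spectrum $\mathbf 1$ is $\HZ$. For $j>0$, the slice $s_j\mathbf 1$ is a finite sum of spectra $\Sigma^{p,j}\HZ/N$ with $N>0$ and $j\le p<2j$ \cite[Theorem 2.12]{RSO}.
\end{enumerate}

\subsubsection*{Excess}
Fix a prime $\ell$. For a spectrum or pointed space $E$, write $M(E)=\mathrm H\F_\ell\wedge E$ for its reduced motive.

\begin{defn}
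An effective $\mathrm H\F_\ell$-module is \emph{Tate} if, for each $t$, its $t$-th slice is a sum of objects $\F_\ell(t)[p]$. It has \emph{excess $\le a$} if in addition only degrees $p\le2t+a$ occur. We add ``below $T$'' if the condition is imposed only for $t<T$. We apply these terms to spaces and spectra through $M$.
\end{defn}

Sums of shifts of $\F_\ell(t)$ form a full subcategory equivalent to $D(\F_\ell)$. Hence these conditions are preserved by extensions, retracts, filtered colimits and desuspension.

If $P$ and $P'$ are $1$-effective, then $s_t(P\otimes P')=s_t(P_{<t}\otimes P'_{<t})$. Filtering by slices gives the following K\"unneth principle. If $P$ and $P'$ are Tate below $t$, then $P\otimes P'$ is Tate below $t+1$, and bounds on the excess add.

\begin{lem}\label{lem:fib}
Let $F\to E\to B$ be a fiber sequence of pointed spaces with $B$ simply connected, and put $G=\Omega B$. Assume that $M(F)$ and $M(G)$ are $1$-effective. Let $K$ be the fiber of $M(E)\to M(B)$, and let $a\le0$. The following hold below any $T\le\infty$.
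\begin{enumerate}[noitemsep,topsep=1pt]
\item If $M(G)$ is $T$-effective (zero, if $T=\infty$), then $M(F)\to M(E)$ is an equivalence on slices.
\item $B$ is Tate if and only if $G$ is. It has excess $\le a$ if and only if $G$ has excess $\le a-1$.
\item If $B$ is Tate, then $F$ is Tate if and only if $E$ is. If $B$ has excess $\le0$, then $F$ has excess $\le a$ if and only if $K$ does.
\end{enumerate}
\end{lem}
\begin{proof}
The spaces $B$ and $E$ are the bar constructions $B(*,G,*)$ and $B(F,G,*)$. The skeletal filtrations of $M(B)$ and $K$ have graded pieces
\[
(M(G)[1])^{\otimes s}\ \ (s\ge1)\qquad\text{and}\qquad M(F)\otimes(M(G)[1])^{\otimes s}\ \ (s\ge0),
\]
respectively. This gives (1).

Only finitely many pieces contribute to each slice. For (2) and (3), induct on the weight $t$. By the K\"unneth principle, the $t$-th slice of every piece after the first is Tate, respectively of excess $\le a$. Therefore the $t$-th slice of the first piece has the property in question if and only if that of the whole object does.
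\end{proof}

\subsubsection*{Infinite loop spaces of spheres}
\begin{prop}\label{prop:QS}
If $2\le t<p\le2t$, then $\Oi S^{p,t}$ has excess $\le p-2t$.
\end{prop}
\begin{proof}
\emph{Step 1: the space is Tate.} By (A), (C) and Lemma~\ref{lem:fib}(2), $K(\Z(j),p')$ is Tate for all $p'>j\ge2$. By part (3), so are the spaces $K(\Z/N(j),p')$ and finite products of such spaces. Put $S=S^{p,t}$. By (D), part (3) applies to the sequences
\[
\Oi S_{<j+1}\longrightarrow\Oi S_{<j}\longrightarrow\Oi\Sigma s_jS,
\]
so each $\Oi S_{<T}$ is Tate. For any $1$-effective and $1$-connective $E$, apply (A) and part (1) to $\Oi E\to\Oi E_{<T}\to\Oi\Sigma f_TE$. This gives
\begin{equation}\label{eq:trunc}
s_jM(\Oi E)\simeq s_jM(\Oi E_{<T})\qquad(j<T).
\end{equation}
Hence $\Oi S$ is Tate. By part (2), it remains to bound the excess when $p=2t-1$.

\emph{Step 2: a smooth model.} Let $U$ be $\A^t\smallsetminus0$ or $\A^t$, pointed by $(1,0,\dots,0)$. Let $h(U)$ be the presheaf of $E_\infty$-monoids of framed correspondences to $U$. A section over $R$ is a finite syntomic $R$-scheme $Z$, with a trivialization of its cotangent complex in $K$-theory and a map $Z\to U$. Let $H_r(U)$ classify finite syntomic subschemes $Z\subset\A^r_R$ with a basis of the conormal module and a map to $U$. By \cite[\S\S2.3, 3.5, 5.1]{EHKSY}:
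\begin{itemize}[noitemsep,topsep=1pt]
\item $H_r(U)$ is a disjoint union of smooth varieties;
\item the natural maps $\colim_rH_r(U)\to h(U)$ and $h(U)^{\mathrm{gp}}\to\Oi\Si U_+$ are motivic equivalences.
\end{itemize}
Note that $H_r(\A^t\smallsetminus0)$ is open in $H_r(\A^t)$.

For $d=(d_1,\dots,d_r)$, let $z_d\in h(U)(k)$ be the framed scheme $x_1^{d_1}=\dots=x_r^{d_r}=0$, with the constant map to $U$. We claim that over a local ring $R$, every $Z\in h(U)(R)$ is a summand of some $z_d$ up to $\A^1$-homotopy.

The scheme $Z$ is semilocal. Hence elementary matrices move the map $Z\to\A^t\smallsetminus0$ to the constant map, and for $U=\A^t$ a linear homotopy does so. Also $K_1(Z)=\mathscr O(Z)^\times$, so the framing comes from an embedding in some $\A^r_R$, with ideal $I$, and elements $\varphi_1,\dots,\varphi_r\in I$ forming a basis of $I/I^2$. Choose monic polynomials $g_j(x_j)\in I^2$ of degrees $d_j>\deg\varphi_j$. The equations $\varphi_j+g_j=0$ define a framed finite scheme on which $I=I^2$. It therefore contains $Z$, with the given framing, as an open and closed subscheme. Scaling the lower order terms to zero is an $\A^1$-homotopy to $z_d$. This proves the claim.

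Form the telescope of $h(U)$ along a sequence in which each $z_d$ occurs infinitely often. By the claim and the group completion theorem \cite{MS}, applied to the stalks of $\operatorname{Sing}^{\A^1}h(U)$, the telescope has the same motive as $\Oi\Si U_+$. Consequently the cofiber $C$ of
\[
M(\Oi\Si(\A^t\smallsetminus0)_+)\longrightarrow M(\Oi\Si\A^t_+)
\]
is an iterated filtered colimit of motives $M(H/H^\circ)$, with $H^\circ$ open in a smooth variety $H$. The displayed map is induced by the projection $\Oi S^{2t-1,t}\times\Oi\mathbf 1\to\Oi\mathbf 1$. So $P=M(\Oi S^{2t-1,t})[1]$ is a retract of $C$.

\emph{Step 3: $P$ has excess $\le0$.} Let $\Theta_j$ be the colimit-preserving functor to $D(\F_\ell)$ given on compact motives by $\operatorname{RHom}(-,\F_\ell(j))^\vee$. It kills $(j+1)$-effective motives. The groups $H^{n,j}(H/H^\circ,\F_\ell)$ vanish for $n>2j$, because this holds for $H$ and $H^\circ$ and because $\mathrm{CH}^j(H)\to\mathrm{CH}^j(H^\circ)$ is onto. Hence $H_n\Theta_j(P)=0$ for $n>2j$.

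Assume inductively that $P$ has excess $\le0$ below $j$. Since $H^{a,b}(k,\F_\ell)=0$ for $a>b$, we get $H_n\Theta_j(P_{<j})=0$ for $n\ge2j$. Thus $H_n\Theta_j(s_jP)=0$ for $n>2j$. The dimension of this group is the multiplicity of $\F_\ell(j)[n]$ in $s_jP$, which completes the induction.
\end{proof}

\subsubsection*{Cells and the tower}
Write $E_\ell$ for the fiber of $E\to E[1/\ell]$, so that $M(E_\ell)=M(E)$.

\begin{lem}\label{lem:cells}
Let $E$ be a $2$-effective and $2$-connective spectrum of excess $\le0$, and let $T<\infty$. Then $(E_\ell)_{<T}$ has a finite filtration $0=E_0\to E_1\to\cdots$ in which $E_n/E_{n-1}$ is a sum of spectra $(S^{n+t,t})_{<T}$ with $t\ge\max(2,n)$.
\end{lem}
\begin{proof}
Say that a $2$-effective spectrum $D=D_{<T}$ satisfies $(*_n)$ if the following holds for each $t<T$. We have $s_t(\HZ\wedge D)=C_t\otimes\Z(t)$ for a complex of abelian groups $C_t$, the homology of $C_t$ lies in degrees $n+t\le p\le2t$, and $H_{2t}C_t$ is free.

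The spectrum $D_1=(E_\ell)_{<T}$ satisfies $(*_1)$. Indeed, $s_t(\HZ\wedge D_1)$ is $\ell$-power torsion with Tate reduction modulo $\ell$. It therefore lies in the localizing subcategory generated by $\Z(t)$, which is equivalent to $D(\Z)$. The bound on the excess gives $H_pC_t=0$ for $p\ge2t$, and $1$-connectivity gives the lower bound.

Suppose that $D$ satisfies $(*_n)$. Then $(\HZ\wedge D)_{<T}$ is $n$-connective. The fiber $I=f_1\mathbf 1$ of $\mathbf 1\to\HZ$ is connective and $1$-effective. So $(I^{\wedge s}\wedge\HZ\wedge D)_{<T}$ is $n$-connective for all $s$, and $(I^{\wedge T}\wedge D)_{<T}=0$. By descending induction, every $(I^{\wedge s}\wedge D)_{<T}$ is $n$-connective. Hence, for $t<T$, both maps in
\[
\pi_{n+t,t}D\longrightarrow\pi_{n+t,t}(\HZ\wedge D)_{<T}=\pi_{n+t,t}f_t\bigl((\HZ\wedge D)_{<T}\bigr)\longrightarrow H_{n+t}C_t
\]
are induced by maps with $n$-connective fibers, and are onto.

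For $\max(2,n)\le t<T$, lift a generating set of $H_{n+t}C_t$, taking a basis when $t=n$. This gives a map from a sum of spectra $(S^{n+t,t})_{<T}$ to $D$, whose cofiber satisfies $(*_{n+1})$. Starting from $D_1$, we obtain $D_1\to D_2\to\cdots$. The spectrum $D_T$ satisfies $(*_n)$ for every $n$, so it is infinitely connective and hence zero. Let $E_n$ be the fiber of $D_1\to D_{n+1}$.
\end{proof}

\begin{defn}
A pointed space is \emph{admissible} if it lies in $O(S^{4,2})$ and has excess $\le0$ at every prime. Its \emph{Adams tower} is defined by $\Y_0=\Y$ and the fiber sequences $\Y_{s+1}\to\Y_s\to\Oi\Si\Y_s$.
\end{defn}

The quadric $Q_m$ is admissible for $m\ge4$, and has excess $\le-1$ if $m$ is odd. For $r\ge2$, the Thom space $\MGL_r$ and the space $\BSL_r$ are admissible. Indeed, their motives are sums of objects $\Z(t)[2t]$, Thom spaces of rank $r$ bundles lie in $O(S^{2r,r})$, and the cofiber of $\BSL_{r-1}\to\BSL_r$ is such a Thom space.

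\begin{thm}\label{thm:tower}
If $\Y$ is admissible and $s\ge1$, then $\Y_s$ lies in $O(S^{4+s,2})$ and has excess $\le-1$ at every prime.
\end{thm}
\begin{proof}
The first assertion is (B). For the second it suffices to treat $s=1$. Put $E=\Si\Y$, fix $T$, and take the filtration of Lemma~\ref{lem:cells}.

Each $\Oi(E_n/E_{n-1})$ is a filtered colimit of finite products of spaces $\Oi(S^{n+t,t})_{<T}$. It has excess $\le0$ below $T$, by Proposition~\ref{prop:QS} and \eqref{eq:trunc}. Apply Lemma~\ref{lem:fib}(3) to $\Oi E_{n-1}\to\Oi E_n\to\Oi(E_n/E_{n-1})$ for $n\ge2$, and use \eqref{eq:trunc} again. Since $T$ is arbitrary, $\Oi E_\ell$ has excess $\le0$.

The stalks of $\Oi\Sigma^{-1}E[1/\ell]$ are $\F_\ell$-acyclic. So $\Oi E$ has excess $\le0$, by Lemma~\ref{lem:fib}(1). The map $M(\Y)\to M(\Oi E)$ is split by the counit of the adjunction, so its fiber is a retract of $M(\Oi E)[-1]$. Lemma~\ref{lem:fib}(3) now shows that $\Y_1$ has excess $\le-1$.
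\end{proof}

\subsection{Complex realization and Galois descent}\label{ss:comparison}
Both theorems of this section follow the same pattern. Let $R$ be a functor that preserves the fiber sequences of the Adams tower. If every $R(\Oi\Si\Y_s)$ is contractible, and the connectivity of $R(\Y_s)$ tends to infinity, then $R(\Y)$ is contractible.

To check the stable hypothesis, we combine Lemma~\ref{lem:cells}, applied to $\Sigma^cE$, with (D). If $E$ is $2$-effective, $2$-connective and of excess $\le-c\le0$, then
\begin{equation}\label{eq:built}
(E_\ell)_{<T}\text{ is a finite extension of sums of spectra }\Sigma^{p,t}\HZ\text{ with }t\ge2,\ p\le2t-c.
\end{equation}

\subsubsection*{Algebraically closed fields}
The next result is a version, with finite coefficients, of the comparison announced in \cite{ABHsurvey}.

\begin{thm}\label{thm:betti}
Let $k$ be algebraically closed, $\Y$ admissible, $N$ a power of $\ell$, and $n\ge\max(2q-2,q+2)$. Then $\Map_*(S^{n,q}/N,\Y)\to\Map_*(S^n/N,\real\Y)$ is an equivalence.
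\end{thm}
\begin{proof}
Let $R(\Y)$ be the fiber, over the base point, of the corresponding map for $S^{n-1,q}/N$. It suffices to show that $R(\Y)$ is contractible. Realization preserves colimits and finite products, hence bar constructions, hence fiber sequences with simply connected base. The connectivity of $R(\Y_s)$ tends to infinity by Theorem~\ref{thm:tower}. It remains to show that $R(\Oi E)$ is contractible for $E=\Si\Y_s$.

Let $\real'E$ be the realization of the $S^1$-spectrum underlying $E$. The functor $\real'$ is exact and preserves sums, and it has a natural map to $\real$. For $1$-connective $E$ we have $\real\Oi E=\Oi\real'E$, since $\real$ commutes with delooping. By (C), $\real'\to\real$ is an equivalence on the spectra in \eqref{eq:built}. By (A), both functors send $f_TE_\ell$ to a $T$-connective spectrum. Letting $T$ grow gives $\real'E/N\simeq\real E/N$.

We are reduced to showing that the fiber of $\map(S^{0,q},E/N)\to\real(E/N)$ has no homotopy in degrees $\ge2q-2$. Levine \cite[\S7]{LevComp} proved that realization is an isomorphism on $\pi_{*,0}$ of effective torsion spectra. So this fiber vanishes for $q$-effective spectra. By \eqref{eq:built}, only the spectra $\Sigma^{p,t}\HZ$ with $t<q$ and $p\le2t$ remain. For these the source is zero, and the fiber is concentrated in degree $p-1\le2q-3$.
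\end{proof}

\subsubsection*{Number fields}
Now let $k$ be a totally imaginary number field, so that $G_k$ has cohomological dimension $2$. For a homotopy type $F(L)$ depending functorially on a finite extension $L/k$, write $F^h$ for the sections over $k$ of the associated \'etale hypersheaf. This is the space of continuous homotopy fixed points of $G_k$ on $\colim_LF(L)$.

The construction preserves finite limits and lowers connectivity by at most $3$. Its analog for spectra preserves sums and commutes with $\Oi$. Put
\[
R(\X,\Y)=\operatorname{fib}\bigl(\Map_*(\X,\Y)\longrightarrow\Map_*(\X,\Y)^h\bigr).
\]

\begin{thm}\label{thm:descent}
Let $c\in\{0,1\}$ and $n\ge\max(q,2q-1-c)$. Then $R(S^{n,q},\Y)$ is contractible in each of the following cases:
\begin{enumerate}[noitemsep,topsep=1pt]
\item $\Y=\Oi E$, where $E$ is $2$-effective, $2$-connective and of excess $\le-c$ at every prime;
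\item $\Y$ is admissible and of excess $\le-c$ at every prime.
\end{enumerate}
\end{thm}
\begin{proof}
Case (2) follows from (1) and Theorem~\ref{thm:tower}. For (1), let $D(E)$ be the fiber of $\map(S^{0,q},E)\to\map(S^{0,q},E)^h$. We must show that $\pi_nD(E)=0$ for $n\ge2q-1-c$.

We use the Beilinson--Lichtenbaum theorem \cite{VoeBK} in the following form. For $u\ge0$, the cone of the map from $\Z(u)$ to the derived pushforward of its \'etale version has cohomology sheaves $\mathscr H^{j-1}_{\text{\'et}}(\Q/\Z(u))$ in degrees $j\ge u+2$, and no others.

We first claim that $D(E)$ is torsion for all effective $E$, and zero for all $(q+2)$-effective $E$. Let $E=\HZ\wedge\Sigma^{0,t}U_+$, with $U$ smooth and projective of dimension $e$. By duality, $\map(S^{0,q},E)$ is a shift of $R\Gamma(U,\Z(e+t-q))$. This satisfies Galois descent rationally, by transfers. It does so integrally if $t\ge q+2$, because the function fields of $U_L$ have cohomological dimension $\le e+2$. These spectra generate the $t$-effective $\HZ$-modules. So the claim holds for $\HZ$-modules, and in particular for slices.

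For compact $E$ and fixed $n$, Levine's convergence theorem \cite[Theorem 7.3]{LevConv} gives a $j_0$ such that $\pi_{n,q}(f_jE)(L)=0$ for all $j\ge j_0$ and all finite $L/k$. Hence $\pi_nD(f_jE)=0$ for large $j$, and the claim follows for compact $E$. Since $D$ preserves colimits, it holds in general.

Now let $E$ be as in (1). By the claim, $D(E)=\bigoplus_\ell D((E_\ell)_{<q+2})$. By \eqref{eq:built}, we may take $E=\Sigma^{p,t}\HZ$ with $t<q+2$ and $p\le2t-c$. Put $u=t-q\le1$. If $u<0$, then $D(E)=0$. Otherwise the Beilinson--Lichtenbaum theorem places the homotopy of $D(E)$ in degrees
\[
\le p-(u+2)-1\le2q+u-3-c\le2q-2-c.\qedhere
\]
\end{proof}

\subsection{Cyclotomic models}\label{ss:models}
Fix a prime $\ell$. Let $S$ be the spectrum of a subfield of $\C$, or of $\mathscr O_K[1/\ell]$ for a number field $K\subset\C$. We need a small amount of relative \'etale homotopy theory, which we set up concretely.

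\subsubsection*{Models}
A \emph{local system} on $S$ is a locally constant \'etale sheaf $Z$ of truncated homotopy types, with finite $\pi_0$, whose other homotopy groups are finite $\ell$-groups. Write $|Z|$ for its stalk at the complex point. A simply connected local system is built, \'etale locally, from finitely many $K(\F_\ell,n)$ by principal fibrations. In particular it defines an $\A^1$-invariant sheaf on smooth $S$-schemes.

Let $W$ be a sphere, a Moore space, $\PP^n$, $\BGL_r$ or $\MGL_r$. Its relative mod $\ell$ \'etale cohomology sheaves are finite and locally constant, with stalks $H^*(\real W,\F_\ell)$. Let $Z$ be simply connected. Induction over the principal fibrations shows that the sheaf $\uMap(W,Z)$ on $S_{\text{\'et}}$ is a local system with stalk $\Map(\real W,|Z|)$. This, and what follows, applies equally to pointed maps.

Suppose that $\real W$ is simply connected. A \emph{model} of $W$ is a tower $Z=(Z_j)$ of simply connected local systems, with a map $W\to\lim Z_j$ that identifies the cohomology sheaves of $W$ with the colimit of those of the $Z_j$. Then $|Z|=\lim|Z_j|$ is the $\ell$-completion of $\real W$, and the towers $(\pi_n|Z_j|)_j$ and $(\pi_n(\real W)/\ell^j)_j$ are pro-isomorphic \cite[\S\S4, 6]{AM}. We write $[\X,Z]_S=\lim_j[\X,Z_j]_S$.

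Models exist. Take $Z_0=*$. Given $Z_j$, let $P$ be the truncation to degrees $\le j$ of the relative mod $\ell$ cochain complex of the cofiber $Z_j/W$. Let $Z_{j+1}$ be the fiber of the tautological map $Z_j\to Z_j/W\to\Oi P^\vee$. Then $W$ lifts to $Z_{j+1}$, and $Z_{j+1}/W\to Z_j/W$ is zero on cohomology in degrees $\le j$. By the relative Hurewicz theorem, the maps $\real W\to|Z_j|$ remain $2$-connected.

Models are also natural. Induction over principal fibrations gives $\uMap(W,Z')=\colim_j\uMap(Z_j,Z')$ for every simply connected local system $Z'$. The same holds after smashing $W$ and the $Z_j$ with a sphere. Thus a map $W\to W'$, or $\Sigma^{2s,s}W\to W'$, over $S$ can be composed with elements of $[\X,Z]_S$.

\subsubsection*{The Galois action}
Let $\X$ be a finite colimit of split tori and homomorphisms. Spheres and Moore spaces are of this form, and so is $\PP^n$, by its standard affine cover. Replacing each torus $T$ by $B(T[\ell^\nu])$ gives a sheaf $\X_{(\nu)}$, on which Galois acts through $(\Z/\ell^\nu)^\times$. The Kummer torsors give maps $\X\to\X_{(\nu)}$. They induce an isomorphism on cohomology in the colimit over $\nu$, as one checks for a single torus. Hence, for a simply connected local system $Z'$,
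\begin{equation}\label{eq:kummer}
\uMap(\X,Z')=\colim_\nu\uMap(\X_{(\nu)},Z').
\end{equation}
For the same reason, if $m\ge2$ then $Q_m\simeq S^{m,w}$ has the model
\begin{equation}\label{eq:spheremodel}
Z_j=\tau_{\le j}\bigl(S^{m-w}\wedge(B\mu_{\ell^j})^{\wedge w}\bigr).
\end{equation}

We use two theorems of Jackowski, McClure and Oliver \cite{JMO92,JMO95}. Self-equivalences of $\BU(r)^\wedge_\ell$ are determined up to homotopy by their effect on rational $\ell$-adic cohomology. The identity component of the space of self-maps is $\BU(1)^\wedge_\ell$, and so is simply connected.

\begin{lem}\label{lem:equiv}
Let $f$ be a map $Q_n\to Q_m$ with $m\ge2$, or a map $\PP^n\to\BGL_r$, over $\bar k$. For $\sigma\in G_k$ we have $\real(\sigma f)=\chi(\sigma)\cdot\real f$ after profinite completion, where the action is \eqref{eq:action}.
\end{lem}
\begin{proof}
Work at one prime, and compose $f$ with the map to a model $Z$ over $k$. By \eqref{eq:kummer}, $\sigma$ acts on the resulting classes by conjugation. Put $a=\chi(\sigma)$. Then $\sigma$ acts by $a$ on $H_1$ of each torus. It therefore acts by $[a^q]$ and $[a^w]$ on the two spheres, and by $[a]$ on $\CP^n$. On $H_{2t}\BU(r)^\wedge_\ell$ it acts by $a^t$, so it acts on $\BU(r)^\wedge_\ell$ by $\psi^a$.
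\end{proof}

\subsubsection*{Maps over rings of cyclotomic integers}
Let $\Gamma\subset\Z_\ell^\times$ be an open subgroup, contained in $1+4\Z_2$ if $\ell=2$. Then $\Gamma$ is procyclic, of $\ell$-cohomological dimension $1$. Let $K\subset\Q(\mu_{\ell^\infty})$ be its fixed field, and let $A=\mathscr O_K[1/\ell]$. Let $k\supset K$ be a totally imaginary number field.

The cohomology of $A$ with finite locally constant $\ell$-primary coefficients is finite, and vanishes above degree $2$ \cite[II.2]{Milne}. The field $K$ has a single prime above $\ell$, and no real place if $\ell=2$. By reciprocity, $\operatorname{Br}(A)$ has no $\ell$-torsion. The Kummer sequence therefore shows that
\begin{equation}\label{eq:brauer}
H^2(A,\mu_{\ell^\nu})\longrightarrow H^2(k,\mu_{\ell^\nu})\quad\text{is zero for all }\nu.
\end{equation}

\begin{lem}\label{lem:brauer}
Let $(B_j)$ be a tower of connected local systems over $A$ such that $|B|=\lim|B_j|$ is simply connected. For $S=\Spec A$ or $\Spec k$, put $\pi_0B(S)=\lim\pi_0B_j(S)$.
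\begin{enumerate}[noitemsep,topsep=1pt]
\item The set $\pi_0B(S)$ is a non-empty torsor under $\lim H^2(S,\pi_2B_j)$, naturally in $B$ and $S$.
\item If $\pi_2|B|$ is a finitely generated $\Z_\ell$-module on which Galois acts by $\chi$, then $\pi_0B(A)\to\pi_0B(k)$ is constant.
\end{enumerate}
\end{lem}
\begin{proof}
The tower of finite groups $\pi_1|B_j|$ has trivial limit, so it is pro-trivial. Using Moore--Postnikov factorizations of the transition maps, we may assume that each $B_j$ is simply connected. Since $S$ has no cohomology above degree $2$, obstruction theory makes $\pi_0B_j(S)$ a non-empty torsor under $H^2(S,\pi_2B_j)$. Over $A$ these sets are finite, so their limit is non-empty. This proves (1).

In (2), the tower $(\pi_2B_j)$ is pro-isomorphic to $(\pi_2|B|/\ell^j)$, whose terms are sums of sheaves $\mu_{\ell^\nu}$. Apply \eqref{eq:brauer}.
\end{proof}

Call a model over $A$ \emph{cyclotomic} if its tower is pulled back, by means of the $\Gamma$-cover $A[\mu_{\ell^\infty}]$, from a tower of homotopy types with continuous $\Gamma$-action. The model \eqref{eq:spheremodel} is cyclotomic.

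\begin{lem}\label{lem:BGL}
The space $\BGL_r$ has a cyclotomic model over $A$.
\end{lem}
\begin{proof}
Let $Z$ be any model. Restrict it along a homomorphism $\widehat\Z\to G_K$ whose composite to $\Gamma$ is onto. The kernel $H$ of $\widehat\Z\to\Gamma$ has order prime to $\ell$. Hence $Z_j'=|Z_j|^{hH}$ is a simply connected $\Gamma$-space with homotopy groups $(\pi_*|Z_j|)^H$. Elements of $H$ act on $|Z|$ by $\psi^1$, which is homotopic to the identity. So $|Z'|\simeq|Z|=\BU(r)^\wedge_\ell$, and $a\in\Gamma$ acts on it by $\psi^a$.

Pull $Z'$ back to $A$, and consider the tower $\uMap(\BGL_r,Z'_j)$. The component of the completion map is Galois invariant, since $\sigma$ acts on source and target by $\psi^{\chi(\sigma)}$. Its limit is $\BU(1)^\wedge_\ell$. Lemma~\ref{lem:brauer}(1) gives a map $\BGL_r\to\lim Z'_j$ over $A$ in this component.
\end{proof}

\begin{prop}\label{prop:lift}
Let $\X$ be a Moore space or $\PP^n$, and let $Z$ be a cyclotomic model. Then every $\Gamma$-invariant element of $[\real\X,|Z|]$ lifts to $[\X,Z]_A$.
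\end{prop}
\begin{proof}
By \eqref{eq:kummer}, the tower $\uMap(\X,Z_j)$ is pulled back from a tower of $\Gamma$-spaces. The given element selects an invariant component of each term. Each component has a homotopy fixed point. Indeed, extensions of $\Gamma$ by finite $\ell$-groups split \cite[I.3.4]{Serre}, and $\Gamma$ has no $\ell$-primary cohomology above degree $1$. The spaces of homotopy fixed points have finite $\pi_0$, so a compatible choice exists. Pull it back to $A$.
\end{proof}

\subsection{Descending maps and vector bundles}\label{ss:main}
Every $\A^1$-homotopy class of maps $Q_n\to Q_m$ over a field is represented by a morphism, by \cite[Theorem 4.2.1]{AHW2} and \cite[Theorem 2]{Asok}. So for quadrics, as for bundles, it suffices to construct motivic homotopy classes.

\subsubsection*{Morphisms of quadrics}
Put $q=\lceil n/2\rceil$ and $w=\lceil m/2\rceil$. In the next proof all maps are pointed.

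\begin{prop}\label{prop:primary}
Let $n>m\ge3$, and let $\alpha\in\pi_n(S^m)$ have $\ell$-power order. Let $k$ be a number field with $\Q(\mu_{2\ell})\subset k\subset\Q(\mu_{\ell^\infty})$, and suppose that $\Gamma=\operatorname{Gal}(\Q(\mu_{\ell^\infty})/k)$ fixes $\alpha$. Then $\alpha$ lifts to $\pi_{n,q}(Q_m)$ over $k$.
\end{prop}
\begin{proof}
We use Section~\ref{ss:models} with $K=k$.

\emph{Step 1: a homotopy fixed point.} With $N$ running over the powers of $\ell$, there is an exact sequence of $\Gamma$-modules
\[
0\longrightarrow\pi_{n+1}(S^m)\otimes\Q_\ell/\Z_\ell\longrightarrow\colim_N[S^n/N,S^m]\longrightarrow\pi_n(S^m)[\ell^\infty]\longrightarrow0.
\]
The left term vanishes unless $m$ is even and $n=2m-2$. In that case it is $\Q_\ell/\Z_\ell$, with $a\in\Gamma$ acting by $a^{2w-q}=a$. In all cases its $H^1(\Gamma,-)$ vanishes. Hence $\alpha$ extends to a $\Gamma$-invariant class $\tilde\alpha\in[S^n/N,S^m]$ for some $N$.

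Put $\X'=S^{n-1,q}/N$ and $\X=\Sigma\X'$, and let $Z$ be the model \eqref{eq:spheremodel}. Theorem~\ref{thm:betti} applies to $\X$ and $Q_m$, using $Q_3\simeq\Omega\BSL_2$ when $m=3$. It shows that the \'etale hypersheaf associated with $\Map_*(\X,Q_m)$ maps to the tower $\uMap_*(\X,Z_j)$ by a pro-isomorphism on homotopy sheaves. Since $k$ has finite cohomological dimension, the descent spectral sequence gives
\begin{equation}\label{eq:hfp}
\pi_0\Map_*(\X,Q_m)^h\cong[\X,Z]_k.
\end{equation}
By Proposition~\ref{prop:lift}, $\tilde\alpha$ lifts to an element $e$ of this set that comes from $[\X,Z]_A$.

It suffices to lift $e$ to $\pi_0\Map_*(\X,Q_m)$, since we can then restrict to $S^{n,q}$. The obstruction is the boundary $\partial e\in\pi_0R(\X',Q_m)$.

\emph{Step 2: $n$ even or $m$ odd.} The space $R(\X',Q_m)$ is the fiber of a self-map of $R(S^{n-1,q},Q_m)$. The latter is contractible by Theorem~\ref{thm:descent}. For $m\ge4$, use $c=0$ if $n$ is even and $c=1$ if $m$ is odd. For $m=3$, use $R(S^{n-1,q},Q_3)=R(S^{n,q},\BSL_2)$.

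\emph{Step 3: $n=2q-1$ and $m=2w$.} The fibers of $Q_m\to\Oi\Si Q_m$ and of $\Si Q_m\to\MGL\wedge Q_m$ have excess $\le-1$. For the first this is Theorem~\ref{thm:tower}. The motive of the second is a sum of objects $\Z(t)[2t-1]$. By Theorem~\ref{thm:descent}, the map
\[
\pi_0R(\X',Q_m)\longrightarrow\pi_0R(\X',\Oi(\MGL\wedge Q_m))
\]
therefore has trivial kernel. For every $s\ge0$ it factors through $\pi_0R(\Sigma^{2s,s}\X',\MGL_{w+s})$, by way of the bottom cell $\Sigma^{2s,s}Q_m\to\MGL_{w+s}$. So it suffices to show, for one $s$, that the image
\[
e'\in\pi_0\Map_*(\Sigma^{2s,s}\X,\MGL_{w+s})^h
\]
of $e$ comes from a map over $k$.

Let $Z'$ be a model of $\MGL_{w+s}$ over $A$. As in \eqref{eq:hfp}, the last set is $[\Sigma^{2s,s}\X,Z']_k$. By naturality of models, $e'$ comes from $A$.

Put $t=q-w$. For large $s$, the space $\Map_*(\real\Sigma^{2s,s}\X,|Z'|)$ has
\[
\pi_0=\pi_{2t}(\MU)/N,\qquad\pi_1=0,\qquad\pi_2=\pi_{2t+2}(\MU)/N.
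\]
Galois acts on $\pi_2$ by $\chi$. Indeed, $\pi_{2t+2}(\MU)\otimes\Z_\ell$ embeds in $H_{2(q+s+1)}(|Z'|)$, where the action is by $\chi^{q+s+1}$, and the source contributes $\chi^{-q-s}$.

The coefficients of the formal group law generate $\pi_*\MU$, and they lift to $\pi_{2*,*}\MGL$ over $\Z$. So, after enlarging $s$, there is a map
\[
x\colon\Sigma^{2s,s}\X\longrightarrow S^{2q+2s,q+s}\longrightarrow\MGL_{w+s}
\]
over $A$ that lies in the same geometric component as $e'$. By Lemma~\ref{lem:brauer}(2), $e'=x$ over $k$.
\end{proof}

\begin{thm}\label{thm:spheres}
Let $\alpha\in\pi_n(S^m)$. Then $\Q(\alpha)$ is a number field, contained in every field over which $\alpha$ is defined. The class $\alpha$ is defined over $\Q(\alpha)(i)$, and all its even multiples are defined over $\Q(\alpha)$.
\end{thm}
\begin{proof}
The cases $m=1$ and $n<m$ are trivial. In the other cases, the containment follows from Lemma~\ref{lem:equiv}. Note that the image of $\pi_{n,q}(Q_m)$ over any field is a subgroup of $\pi_n(S^m)$.

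Modulo torsion, $\pi_n(S^m)$ is zero or is generated by the identity, a Hopf map or a Whitehead square. These classes lift over $\Q$. The Hopf maps are the Hopf constructions on $Q_1$, $Q_3$ and $Q_7$. The Whitehead square is the usual map $\Sigma(Q_{m-1}\wedge Q_{m-1})\to\Sigma Q_{m-1}\simeq Q_m$, for $m$ even. In particular they are fixed by $\widehat\Z^\times$.

The action is additive and preserves primary components. We may therefore assume that $\alpha$ has $\ell$-power order. Composition with the Hopf map $Q_3\to Q_2$ reduces the case $m=2$ to $m=3$. So we may also assume $n>m\ge3$.

Now $\Q(\alpha)$ is a number field inside $\Q(\mu_{\ell^\infty})$. By Proposition~\ref{prop:primary}, $\alpha$ has a lift $f$ over $L=\Q(\alpha)(\mu_{2\ell})$. Embed $\Spec L$ as a closed point of $\A^1_{\Q(\alpha)}$. The collapse map $\PP^1\to\PP^1\wedge\Spec L_+$ realizes to a pinch map of degree $1$ on each summand. Suspending it gives a composite
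\[
S^{n,q}\longrightarrow S^{n,q}\wedge\Spec L_+\xrightarrow{\ f\ }Q_m
\]
over $\Q(\alpha)$. Its realization is the sum of the realizations of the conjugates of $f$, which is $[L:\Q(\alpha)]\,\alpha$ by Lemma~\ref{lem:equiv}. If $\ell$ is odd, this degree divides $\ell-1$, so $\alpha$ lifts over $\Q(\alpha)$. If $\ell=2$, the degree divides $2$ and $L=\Q(\alpha)(i)$.
\end{proof}

\begin{ex}\label{ex:roots}
For $\alpha_1$ and $\alpha_1^2$, the integer $q-w$ equals $p-2$ and $2p-3$. Both are $\equiv-1$ modulo $p-1$, so \eqref{eq:explicit} gives $\Q(\alpha_1)=\Q(\alpha_1^2)=\Q(\mu_p)$. Likewise, a generator of $\pi_6(S^3)=\Z/12$ is defined over $k$ exactly when $\mu_{12}\subset k$.

Given $N$, choose $j\ge1$ such that the exponent of $(\Z/N)^\times$ divides $2j$. The image of $J$ in the $(4j-1)$-stem contains an element $\alpha$ of order $N$ \cite{Adams}. Represent it on a sphere of large odd dimension. Then $q-w=2j-1$, so $\Q(\alpha)=\Q(\mu_N)$. Thus every root of unity is needed for some class.
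\end{ex}

\begin{ex}\label{ex:kappa}
The stable class $\kappa\in\pi_{30}(S^{16})$ has order $2$, so $\Q(\kappa)=\Q$. A representative $Q_{30}\to Q_{16}$ over $\mathbb R$ would commute with complex conjugation. It would give a $C_2$-equivariant stable map $S^{7+7\sigma}\to S^0$, where $\sigma$ is the sign representation. Passing to homotopy orbits would extend $\kappa$ from the bottom cell to $\Sigma^7(\mathbb{RP}^\infty/\mathbb{RP}^6)$. Since $\mathrm{Sq}^2x^7=x^9$, the $9$-cell of $\mathbb{RP}^\infty/\mathbb{RP}^6$ is attached to the bottom cell by $\eta$. We would get $\eta\kappa=0$, which is false \cite{Toda}.
\end{ex}

\subsubsection*{Vector bundles on projective space}
\begin{lem}\label{lem:BSL}
Over $\overline\Q$, the map $\Map_*(S^{2q-1,q},\BSL_r)\to\Map_*(S^{2q-1},\mathrm{BSU}(r))$ is an equivalence for $q\ge r\ge2$.
\end{lem}
\begin{proof}
We compare $\pi_{j,q}\BSL_r$ with $\pi_j\mathrm{BSU}(r)$ for $j\ge2q-1$. The space $\mathrm{SL}_e/\mathrm{SL}_{e-1}\simeq\A^e\smallsetminus0$ is rationally $K(\Z(e),2e-1)$ \cite[Theorem 5.3.3]{AFHloc}. Hence $\pi_{j,q}\BSL_r$ is torsion unless $(j,q)=(2r,r)$, when it has rank $\le1$. On the topological side, $\pi_j$ is finite for $j>2r$.

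Exclude $(j,q)=(2r-1,r)$ for the moment. Then the groups in degree $j+1$ are torsion on both sides. So Theorem~\ref{thm:betti}, in the colimit over $N$, identifies the torsion subgroups in degree $j$. This settles all cases with $j>2r$, and shows that $\pi_{2r,r}\BSL_r$ is torsion-free.

Finally, $\mathrm{SL}/\mathrm{SL}_r$ is $(r-1)$-connected \cite{Morel}. Hence $\pi_{2r-1,r}\BSL_r=\pi_{2r-1,r}\BSL=0$, and $\pi_{2r,r}\BSL_r$ surjects onto $\pi_{2r,r}\BSL=\Z$. The generator of the last group realizes to the Bott class, so the two remaining comparisons are bijective.
\end{proof}

\begin{thm}\label{thm:bundles}
Let $V$ be a topological vector bundle of rank $r$ on $\CP^n$. Then $\Q(V)$ is a number field, contained in every field over which $V$ is defined, and $V$ is defined over $\Q(V)(i)$.
\end{thm}
\begin{proof}
The containment follows from Lemma~\ref{lem:equiv}. Line bundles are defined over $\Q$, so let $r\ge2$.

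\emph{Step 1: the stable range.} Put $d=\min(n,r-1)$. The group $K^0(\CP^d)$ is generated by line bundles. So $V|_{\CP^d}$ is stably isomorphic to the realization of a bundle $P$ on $X_{d,\Z}$, of some rank $r'\ge r$. The fiber of $\BGL_r\to\BGL_{r'}$ is $(r-1)$-connected. Hence, over $\Q$, the classifying map of $P$ lifts to a map $f\colon\PP^d\to\BGL_r$, and $f$ realizes $V|_{\CP^d}$. This finishes the proof if $n<r$. Assume from now on that $n\ge r$, so $d=r-1$.

\emph{Step 2: the space of extensions.} For $q\ge d$, let $\E_q(L)$ be the space of extensions of $f$ to $\PP^q_L$, and let $\E_q^{\mathrm{top}}$ be its topological analog. For $q\ge r$ the space $\Map_*(S^{2q-1,q},B\Gm)$ is contractible. So the cofiber sequence $S^{2q-1,q}\to\PP^{q-1}\to\PP^q$ exhibits $\E_q$ as the fiber, over the constant map, of
\[
\E_{q-1}\longrightarrow\Map_*(S^{2q-1,q},\BGL_r)\simeq\Map_*(S^{2q-1,q},\BSL_r).
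\]
Induct on $q$, using Lemma~\ref{lem:BSL} and Theorem~\ref{thm:descent}. For every totally imaginary number field $k$ we obtain
\begin{equation}\label{eq:E}
\E_n(\overline\Q)\simeq\E_n^{\mathrm{top}}\qquad\text{and}\qquad\E_n(k)\simeq\E_n^h.
\end{equation}
In particular $V$ is defined over some number field, so $\Q(V)$ is a number field. Put $k=\Q(V)(i)$.

The components of $\Map(\CP^d,\BU(r))$ have
\begin{equation}\label{eq:base}
\pi_1=K^{-1}(\CP^d)=0,\qquad\pi_2=K^{-2}(\CP^d)=\Z^r,
\end{equation}
and these groups are unchanged on replacing $\BU(r)$ by $\BU(r')$. Therefore $\pi_0\E_n^{\mathrm{top}}$ injects into $[\CP^n,\BU(r)]$. That set in turn injects into the set of classes of maps between profinite completions \cite[Theorem 3.2]{Sullivan}. By Lemma~\ref{lem:equiv}, the component $\E_V\subset\E_n(\overline\Q)$ corresponding to $V$ is stable under $G_k$. By \eqref{eq:E}, it suffices to find a homotopy fixed point in $\E_V$.

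The homotopy groups of $\E_V$ are built from the finite groups $\pi_j\BU(r)$ with $j>2r$. Its fundamental group $\pi$ is an iterated central extension, hence nilpotent. As $k$ has cohomological dimension $2$, the only obstruction is the splitting of the extension of $G_k$ by $\pi$ that $\E_V$ defines. Since $\pi$ is the product of its Sylow subgroups $\pi_{(\ell)}$, it suffices to split the induced extension by each $\pi_{(\ell)}$.

\emph{Step 3: splitting at $\ell$.} Let $\Gamma$ be the image of $G_k$ in $\Z_\ell^\times$. Since $i\in k$, it satisfies the hypothesis of Section~\ref{ss:models}. Let $A$ be the corresponding ring. Choose a cyclotomic model $Z$ of $\BGL_r$ by Lemma~\ref{lem:BGL}. By Proposition~\ref{prop:lift}, $V$ lifts to some $g\in[\PP^n,Z]_A$.

We claim that $g|_{\PP^d}$ and $f$ agree in $[\PP^d,Z]_k$. They lie in the same geometric component of the tower $\uMap(\PP^d,Z_j)$. By \eqref{eq:base}, its limit is simply connected with $\pi_2=\Z_\ell^r$. The Chern classes embed this group in $\bigoplus_{e=1}^rH^{2e-2}(\PP^d_{\overline\Q},\Z_\ell(e))$, so Galois acts on it by $\chi$. By Lemma~\ref{lem:brauer}(1), we may check the claim after mapping to a model of $\BGL_{r'}$ over $A$. There $f$ also comes from $A$, because $P$ does. The claim follows from Lemma~\ref{lem:brauer}(2).

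Let $F_j$ be the fiber of $\uMap(\PP^n,Z_j)\to\uMap(\PP^d,Z_j)$ over $f$. Let $F_j^\circ$ be the component that receives $\E_V$. By the claim, every $F_j$ has a section over $k$ lying above the class of $V$. The components above that class form one orbit under the fundamental group of the base, and these fundamental groups are pro-trivial. So a section of $F_{j'}$, for $j'\gg j$, projects to a section of $F_j^\circ$.

Thus the extension of $G_k$ by $\pi_1|F_j^\circ|$ splits for every $j$. The limit of the $|F_j^\circ|$ is the $\ell$-completion of $\E_V$, so $\pi_{(\ell)}\to(\pi_1|F_j^\circ|)_j$ is a pro-isomorphism. For $j'\gg j\gg0$, the image of the $j'$-th extension in the $j$-th is therefore the extension by $\pi_{(\ell)}$. Hence that extension splits.
\end{proof}

\begin{ex}\label{ex:rees}
For $\alpha\in\pi_{2n-1}(S^3)=\pi_{2n}\BU(2)$ with $n\ge2$, let $\xi_\alpha$ be the pullback of the corresponding bundle along the collapse $\CP^n\to S^{2n}$. Then $a\cdot\xi_\alpha=\xi_{a^{2-n}\alpha}$. The bundles $\xi_\alpha$ form the orbit of the trivial bundle under an action of $\pi_{2n}\BU(2)$. So $\xi_\alpha\cong\xi_\beta$ if and only if $\xi_{\alpha-\beta}$ is trivial.

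Take $p$ odd, $n=2p-1$ and $\alpha=\alpha_1^2$, so that $\xi_\alpha=\xi_p$. This bundle is non-trivial \cite{Rees}, and $a^{2-n}\equiv a\pmod p$. Hence its stabilizer is $\{a\equiv1\bmod p\}$, and $\Q(\xi_p)=\Q(\mu_p)$. Conversely, $\xi_p$ is defined over $\Q(\mu_p)$ by \cite{AFH}, or by Theorem~\ref{thm:spheres} and clutching. This completes the proof of Corollary~\ref{ci}.
\end{ex}

\begin{footnotesize}
\begin{thebibliography}{EHKSY21}
\bibitem[Ada66]{Adams} J.~F. Adams. On the groups $J(X)$, IV. \emph{Topology} 5 (1966).
\bibitem[AM69]{AM} M.~Artin and B.~Mazur. \emph{Etale homotopy}. Lecture Notes in Math. 100, Springer, 1969.
\bibitem[Aso22]{Asok} A.~Asok. Affine representability of quadrics revisited. \emph{J. Algebra} 608 (2022).
\bibitem[ABH23]{ABH} A.~Asok, T.~Bachmann and M.~J. Hopkins. On $\PP^1$-stabilization in unstable motivic homotopy theory. \emph{Ann. of Math.}, to appear; arXiv:2306.04631.
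\bibitem[ABH26]{ABHsurvey} A.~Asok, T.~Bachmann and M.~J. Hopkins. Algebraic vs.\ analytic: a survey. arXiv:2607.26190.
\bibitem[ADF17]{ADF} A.~Asok, B.~Doran and J.~Fasel. Smooth models of motivic spheres and the clutching construction. \emph{Int. Math. Res. Not.} (2017).
\bibitem[AFH20]{AFH} A.~Asok, J.~Fasel and M.~J. Hopkins. Algebraic vector bundles and $p$-local $\A^1$-homotopy theory. arXiv, 2020.
\bibitem[AFH22]{AFHloc} A.~Asok, J.~Fasel and M.~J. Hopkins. Localization and nilpotent spaces in $\A^1$-homotopy theory. \emph{Compos. Math.} 158 (2022).
\bibitem[AHW17]{AHW1} A.~Asok, M.~Hoyois and M.~Wendt. Affine representability results in $\A^1$-homotopy theory, I. \emph{Duke Math. J.} 166 (2017).
\bibitem[AHW18]{AHW2} A.~Asok, M.~Hoyois and M.~Wendt. Affine representability results in $\A^1$-homotopy theory, II. \emph{Geom. Topol.} 22 (2018).
\bibitem[Bac17]{Bachmann} T.~Bachmann. The generalized slices of Hermitian $K$-theory. \emph{J. Topol.} 10 (2017).
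\bibitem[BBX25]{BBX} T.~Bachmann, R.~Burklund and Z.~Xu. Motivic stable stems and Galois approximations of cellular categories. Preprint, 2025.
\bibitem[EHKSY21]{EHKSY} E.~Elmanto, M.~Hoyois, A.~A. Khan, V.~Sosnilo and M.~Yakerson. Motivic infinite loop spaces. \emph{Camb. J. Math.} 9 (2021).
\bibitem[FH26]{FH} J.~Fasel and W.~Hornslien. Exotic Hopf maps, weight shifting and applications to vector bundles. arXiv:2604.12541.
\bibitem[GW25]{GW} S.~Gant and B.~Williams. Motivic homotopy groups of spheres and free summands of stably free modules. arXiv:2510.10033.
\bibitem[JMO92]{JMO92} S.~Jackowski, J.~McClure and B.~Oliver. Homotopy classification of self-maps of $BG$ via $G$-actions, I, II. \emph{Ann. of Math.} 135 (1992).
\bibitem[JMO95]{JMO95} S.~Jackowski, J.~McClure and B.~Oliver. Self homotopy equivalences of classifying spaces of compact connected Lie groups. \emph{Fund. Math.} 147 (1995).
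\bibitem[Lev13]{LevConv} M.~Levine. Convergence of Voevodsky's slice tower. \emph{Doc. Math.} 18 (2013).
\bibitem[Lev14]{LevComp} M.~Levine. A comparison of motivic and classical stable homotopy theories. \emph{J. Topol.} 7 (2014).
\bibitem[MS76]{MS} D.~McDuff and G.~Segal. Homology fibrations and the ``group-completion'' theorem. \emph{Invent. Math.} 31 (1976).
\bibitem[Mil06]{Milne} J.~S. Milne. \emph{Arithmetic duality theorems}. Second edition, 2006.
\bibitem[Mor12]{Morel} F.~Morel. \emph{$\A^1$-algebraic topology over a field}. Lecture Notes in Math. 2052, Springer, 2012.
\bibitem[Ree78]{Rees} E.~Rees. Some rank two bundles on $P_n\mathbf C$, whose Chern classes vanish. In Lecture Notes in Math. 683, Springer, 1978.
\bibitem[RS\O19]{RSO} O.~R\"ondigs, M.~Spitzweck and P.~A. \O stv\ae r. The first stable homotopy groups of motivic spheres. \emph{Ann. of Math.} 189 (2019).
\bibitem[Ser97]{Serre} J.-P. Serre. \emph{Galois cohomology}. Springer, 1997.
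\bibitem[Sul74]{Sullivan} D.~Sullivan. Genetics of homotopy theory and the Adams conjecture. \emph{Ann. of Math.} 100 (1974).
\bibitem[Tod62]{Toda} H.~Toda. \emph{Composition methods in homotopy groups of spheres}. Princeton Univ. Press, 1962.
\bibitem[Voe10]{VoeEM} V.~Voevodsky. Motivic Eilenberg--MacLane spaces. \emph{Publ. Math. IH\'ES} 112 (2010).
\bibitem[Voe11]{VoeBK} V.~Voevodsky. On motivic cohomology with $\mathbf Z/l$-coefficients. \emph{Ann. of Math.} 174 (2011).
\bibitem[Woo93]{Wood} R.~M.~W. Wood. Polynomial maps of affine quadrics. \emph{Bull. London Math. Soc.} 25 (1993).
\end{thebibliography}
\end{footnotesize}
\end{document}
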